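\documentclass[11pt]{article}
\usepackage{lmodern,amsmath,amssymb,amsthm,fullpage}
\usepackage[ruled]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\size}{\operatorname{size}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{Selling to Many Bidders using Small Lotteries}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the computation of revenue-optimal dominant-strategy auctions with many bidders
and few goods. For any fixed number of goods and any constant $\eps>0$, we compute in
polynomial time an auction that earns a $1-\eps$ fraction of the optimal dominant-strategy
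revenue. The bidders are independent and may be additive or unit-demand. Each has her own
finitely supported distribution, with arbitrary correlation across goods, and the supplies
are arbitrary. The auction is exactly truthful, individually rational and feasible on every
bid profile. Exact optimization is \#P-hard already for two goods, and earlier approximation
schemes for many bidders required them to be identically distributed.

We obtain the same guarantee for combinatorial auctions with a fixed number of items and
arbitrary valuations.

Our proof parallels an idea that Cheng, Diakonikolas and Stewart used for anonymous games:
perturb an exact solution until low-order moments describe the aggregate of the players.
We show that an optimal auction can be perturbed so that all but a bounded number of bidders
buy only small lotteries, and that the first moment of their total demand is then all the
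seller needs to control.
\end{abstract}

\section{Introduction}

An auction is dominant-strategy incentive compatible (DSIC) if truthful bidding maximizes each
bidder's expected utility whatever the others bid. Such auctions are attractive because a bidder
needs no beliefs about her competitors. For a single item and independent bidders,
Myerson~\cite{Mye81} found the revenue-optimal auction, and it is DSIC. For two or more goods,
optimal DSIC auctions are known only for special distributions
(see, e.g.,~\cite{Yao17,LLW26,OM26}).

The computational problem is well understood under the weaker requirement of Bayesian incentive
compatibility (BIC), where truthfulness holds only on average over the other bids.
Cai, Daskalakis and Weinberg~\cite{CDW12a,CDW12b} and Alaei {\em et al.}~\cite{AFH12} optimize
revenue in time polynomial in the total number of types of all bidders. They work with interim
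allocation probabilities, which do not capture dominant-strategy constraints. The two optima
also differ, even for two goods~\cite{Yao17}.

Much less is known for DSIC auctions. The optimum is the value of a linear
program~\cite{CS02,DFK11} whose size is exponential in the number of bidders.
Liu, Liu and Wang~\cite{LLW26} recently showed that exact optimization is \#P-hard, even for two
items with i.i.d.\ values. For additive bidders, Yao~\cite{Yao15} gave a reduction to
single-bidder problems that loses a constant factor. Approximation schemes for many bidders are
known under symmetry. Daskalakis and Weinberg~\cite{DW12} treat a fixed number of items and
identically distributed bidders. Their values are bounded (with additive error) or have monotone
hazard rates, and their auction is only approximately DSIC. Cai and Huang~\cite{CH13} treat
identically distributed additive bidders whose item values are independent with monotone hazard
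rates. The schemes of Kothari {\em et al.}~\cite{KMS19} and of Lin, Shi and Xie~\cite{LSX26}
allow many independent items, but have a single buyer. In practice one resorts to learned
auctions~\cite{DFN19} and numerical upper bounds~\cite{Ma26}.

This leaves open whether the optimal DSIC revenue from many different bidders can be approached
in polynomial time. To our knowledge, the answer was unknown even for two goods and additive
bidders. We answer the question affirmatively for every fixed number of goods.

\subsection{Our Results and Techniques}

Our goal is to resolve the following problem.
\begin{quote}\em
Given $n$ independent bidders and a bounded number of goods, can a DSIC auction with nearly
optimal revenue be computed in polynomial time?
\end{quote}
As in the BIC results above, the input lists each bidder's types and their probabilities.
We write $N$ for its length, and $\OPT$ for the largest expected revenue of a randomized auction
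that is DSIC and ex post individually rational (IR).

\paragraph{Upper Bounds.}
Our main theorem concerns bidders who are additive up to a demand constraint. This class
includes additive and unit-demand bidders.

\begin{theorem}[Main]\label{thm:main}
For any $\eps\in(0,1)$, any $k$ goods with arbitrary supplies, and any $n$ independent bidders
who are additive up to a demand constraint, a DSIC and ex post IR auction with revenue at least
$(1-\eps)\OPT$ can be computed deterministically in time $N^{2^{O(k^2/\eps)}}$.
\end{theorem}

No assumption is made on the range of the values or the shape of the distributions.
Our second theorem allows complements. In an {\em anonymous environment} there are $k$ services,
each bidder receives at most one, and feasibility is a downward-closed condition on the numbers
of bidders who receive each service.

\begin{theorem}\label{thm:anon}
Fix $k$, $m$ and $\eps\in(0,1)$. For any $n$ independent bidders in an anonymous environment with
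$k$ services and at most $m$ winners, a DSIC and ex post IR auction with revenue at least
$(1-\eps)\OPT$ can be computed in polynomial time. In particular, this holds for combinatorial
auctions with a fixed number of items and arbitrary nonnegative valuations.
\end{theorem}

\noindent{\bf\em Overview of Techniques.}
Our plan has a parallel in the work of Cheng, Diakonikolas and Stewart~\cite{CDS17} on anonymous
games. They perturb an exact equilibrium by forcing a little randomization on every player.
The sum of the players' actions then becomes so spread out that a few moments determine it,
and a search over these moments takes polynomial time.

In an auction, the relevant sum is the total demand. Suppose that every bidder buys, from a fixed
menu, a lottery that uses a tiny share of the supply. The total demand is then a sum of many small
independent vectors, and it suffices to constrain its first moment (Lemma~\ref{lem:moment}).
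Supply constraints are one-sided, so Chebyshev's inequality can take the place of the Fourier
analysis in~\cite{CDS17}.

The main work is to find the perturbation, since an optimal auction may give a whole good to one
bidder. The usual way to modify a mechanism is to discount the prices and let the bidder choose
again. This fails for DSIC auctions: the other bidders' lotteries were set on the assumption that
she keeps her old choice, so her new choice may be infeasible. We need a perturbation under which
each bidder either essentially keeps her lottery or moves to a small one.

We divide the types into {\em rare} and {\em frequent} ones, so that only a bounded number of
bidders are rare in expectation. We mix the optimal auction with a posted-price sale of very small
weight, and charge a much smaller fee for access to large lotteries. The fee drives all frequent
types to small lotteries. The sale retains every type that has a value noticeably above its posted
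price. The bidders who leave were therefore paying little more than the posted prices, and we
recover their payments by reselling their goods as many small lotteries
(Proposition~\ref{prop:perturb} and Lemma~\ref{lem:value}). After this, a bidder's menu need only
depend on the rare bids of the others, which gives a linear program of polynomial size.

Several ingredients are familiar. Separating a sparse part from a spread-out part goes back to
Daskalakis and Papadimitriou~\cite{DP15}. Without rare types, our program is the ex ante
relaxation of Alaei~\cite{Ala11}. Splitting revenue at threshold prices appears in~\cite{Yao15},
and mixing in a simple mechanism to steer incentives appears in~\cite{NST12}.
Lemma~\ref{lem:truncate} halves the bidders at random, as in random-sampling
auctions~\cite{GHW01}.

\paragraph{Lower Bounds.}
Known results limit how far Theorem~\ref{thm:main} can be strengthened. Taking $\eps=0$ is
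\#P-hard for $k=2$~\cite{LLW26}, and $\OPT$ cannot be replaced by the optimal BIC
revenue~\cite{Yao17}.

\medskip
\noindent{\bf Remark.}
The degree of our polynomial grows quickly with $k$ and $1/\eps$. We do not settle whether there
is a fully polynomial scheme for fixed $k$, or any scheme when $k$ is part of the input.

\section{Notation and Background}\label{sec:background}

We write $e_1,\dots,e_k$ for the standard basis of $\R^k$ and $b_+=\max\{b,0\}$.
Inequalities between vectors are coordinatewise.

\paragraph{Bidders and Goods.}
Good $j\in[k]$ has an integer supply $s_j\ge1$, and $s=(s_1,\dots,s_k)$. Bidder $i\in[n]$ receives
at most one unit of each good and at most $d_i\in[k]$ goods in total. Her {\em lotteries} form the
set $X_i=\{x\in[0,1]^k:\|x\|_1\le d_i\}$. Her type $v_i$ is drawn from a distribution with finite
support $T_i\subset\R_+^k$, independently of the other bidders, and type $t$ values lottery $x$ at
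$t\cdot x$. All input numbers are rational. A {\em profile} is an element $v$ of $T=\prod_iT_i$,
and $v_{-i}$ omits bidder $i$.

Lotteries $x_1,\dots,x_n$ are {\em feasible} if $\sum_ix_i\le s$. These constraints define a flow
polytope with integer capacities. Hence feasible lotteries are the marginals of a distribution
over integral allocations, which can be found in polynomial time.

\paragraph{Dominant-Strategy Auctions.}
A {\em rule} for bidder $i$ assigns to each $t\in T_i$ an {\em option}
$(x(t),p(t))\in X_i\times\R_+$ such that
\[
t\cdot x(t)-p(t)\ \ge\ \max\{0,\ t\cdot x(t')-p(t')\}\qquad\text{for all }t,t'\in T_i .
\]
The rules form a polytope $\M_i$ that contains the zero rule, so rules can be averaged and scaled
down. Any finite list of options that contains $(0,0)$ yields a rule when each type is assigned a
favorite option. Requiring $p\ge0$ loses nothing: if the lowest price is $-c<0$, then every type
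has utility at least $c$, and all prices can be raised by $c$.

A {\em mechanism} $(x,p)$ specifies a rule $(x_i(\cdot,v_{-i}),p_i(\cdot,v_{-i}))\in\M_i$ for every
$i$ and $v_{-i}$. This is exactly the DSIC and ex post IR condition, with utilities taken in
expectation over the lottery. An {\em auction} is a mechanism that is feasible at every profile.
Its revenue is $\sum_i\E[p_i(v)]$, and $\OPT$ is the maximum revenue of an auction.

As in~\cite{DFK11}, an auction extends to arbitrary bids in $\R_+^k$. A bidder gets nothing if some
other bid is outside its support. Otherwise, if her own bid is outside the support, she takes a
favorite among $(0,0)$ and the options of her rule.

\paragraph{Small Lotteries.}
Throughout, $\delta>0$ is an accuracy parameter such that $1/\delta\ge12$ is an integer, and
$\eta=\delta^3/k$. The {\em size} of a lottery is $\size(x)=\sum_jx_j/s_j$, and $x$ is {\em small}
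if $\size(x)\le\eta$. Our structural results use only three properties of feasibility.
\begin{itemize}
\item[(F1)] The feasible set is convex, and is closed under replacing any lottery by $0$.
\item[(F2)] It is feasible to give one bidder any of her lotteries and the others nothing.
\item[(F3)] Feasible lotteries satisfy $\sum_i\size(x_i)\le k$.
\end{itemize}

\section{Searching Fewer Profiles: Proof of Theorem~\ref{thm:main}}

We first define a linear program that treats rare types exactly and frequent types through a first
moment, and we turn any of its solutions into an auction (Lemma~\ref{lem:moment}). We then choose
the rare types and use our perturbation result (Proposition~\ref{prop:perturb}) to show that the
value of the program is nearly $\OPT$ (Lemma~\ref{lem:value}).

Suppose that each $T_i$ is partitioned into rare and frequent types, and let $r\ge0$ be an integer.
A {\em pattern} is a set $A$ of pairs $(i,t)$ with distinct bidders $i$, where $t$ is a rare type
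of $i$. We write $i\in A$ if bidder $i$ occurs in $A$, and $A-i$ for $A$ without her pair.
Let $A(v)$ and $A(v_{-i})$ be the patterns formed by the rare types in $v$ and in $v_{-i}$.

The variables are a rule $(x_i^A,p_i^A)\in\M_i$ for each pattern $A$ with $|A|\le r$ and each
$i\notin A$. For $|A|>r$, these symbols denote the zero rule. The first moment of the frequent
bidders' demand is
\[
\mu^A=\sum_{i\notin A}\E\big[x_i^A(v_i)\mid v_i\text{ is frequent}\big],
\]
where a bidder with no frequent type contributes $0$. The program is
\begin{align}
\text{maximize}\quad
 &\sum_i\ \sum_{A:\,i\notin A}\Pr[A(v_{-i})=A]\cdot\E[p_i^A(v_i)]\tag{LP}\label{lp}\\
\text{subject to}\quad
 &\size(x_i^A(t))\le\eta &&\text{for all }A,\ i\notin A,\text{ and frequent }t\in T_i,\label{eq:small}\\
 &\sum_{(i,t)\in A}x_i^{A-i}(t)+\mu^A\le s &&\text{for all }A\text{ with }|A|\le r+1.\label{eq:supply}
\end{align}

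\begin{lemma}\label{lem:moment}
Every solution of \eqref{lp} with value $V$ yields an auction with revenue at least
$\frac{1-\delta}{1+2\delta}V$. The auction can be run in time polynomial in the size of the solution.
\end{lemma}

\begin{proof}
Given $i$ and $v_{-i}$, put $A=A(v_{-i})$ and
\[
Y_i=\sum_{l\notin A,\ l\ne i}x_l^A(v_l).
\]
This is what the other frequent bidders would demand if $i$ were frequent. We {\em admit} bidder
$i$ if $Y_i\le\mu^A+\delta s$. An admitted bidder faces the rule $(x_i^A,p_i^A)/(1+2\delta)$, and
any other bidder faces the zero rule. Her rule depends only on $v_{-i}$, so this is a mechanism.

For feasibility, fix $v$ and let $A=A(v)$. If $|A|>r+1$, every bidder faces the zero rule.
Otherwise, before scaling, the rare bidders demand at most $s-\mu^A$ by~\eqref{eq:supply}.
If no frequent bidder is admitted, we are done. If a frequent bidder $i$ is admitted, then
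$A(v_{-i})=A$, and all frequent bidders together demand at most
\begin{equation}\label{eq:frequent}
Y_i+x_i^A(v_i)\le\mu^A+\delta s+\eta s\le\mu^A+2\delta s .
\end{equation}
The total is at most $(1+2\delta)s$, so the scaled lotteries are feasible.

For revenue, condition on $A(v_{-i})=A$, where $|A|\le r$. Coordinate $j$ of $Y_i$ is a sum of
independent variables in $[0,\eta s_j]$, with mean at most $\mu_j^A\le s_j$. Its variance is
therefore at most $\eta s_j^2$. By Chebyshev's inequality and a union bound, bidder $i$ is refused
with probability at most $k\eta/\delta^2=\delta$. Admission is independent of $v_i$, so her
conditional expected payment is at least $\frac{1-\delta}{1+2\delta}\E[p_i^A(v_i)]$.
Averaging over $A$ and summing over $i$ gives the claim.
\end{proof}

\paragraph{Warm-up: Large Supplies.}
If $s_j\ge k/\eta$ for all $j$, then every lottery is small. We may declare all types frequent, so
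that the only pattern is empty. Averaging each bidder's rules in an optimal auction over $v_{-i}$
gives a solution of \eqref{lp} with value $\OPT$, and Lemma~\ref{lem:moment} finishes the proof.

\paragraph{The General Case: Arbitrary Supplies.}
We use the following constants, which depend only on $k$ and $\delta$:
\begin{gather*}
L=\frac k\delta,\qquad B=\frac{2^Lk}{\eta},\qquad W=\frac{kB}{\eta},\qquad
\Lambda=L(W+1),\qquad C=4k\Lambda,\qquad h=\frac{Ck\Lambda}{\delta},\\
\theta=\frac{\delta}{h+1+B},\qquad G=\frac{2k^2B}{\delta\theta},\qquad
\Gamma=\frac{CB}{\delta},\qquad r=\frac{8(k\Lambda+G^k\Gamma)}{\delta}.
\end{gather*}
All but $\theta$ are integers, and $r=2^{O(k^2/\delta)}$. We assume $n\ge\Lambda$, adding dummy
bidders whose only type is $0$ if necessary. This does not change $\OPT$.

We begin with the posted prices. Let $\beta_j$ be the largest $b\ge0$ with
$\sum_i\Pr[v_{ij}\ge b]\ge\Lambda$, and let $\beta^*=\max_j\beta_j$. A type $t$ is {\em high} if
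$t_j>\beta_j$ for some $j$. By the maximality of $\beta_j$, the expected number of high bidders is
at most $k\Lambda$. The profit available from bidder $i$ beyond the posted prices is
\[
\pi_i=\max_{(x,p)\in\M_i}\E[p(v_i)-\beta\cdot x(v_i)]\ \ge\ 0,
\]
which is the value of a linear program of polynomial size. Put $\bar\pi=\sum_i\pi_i$.
The next claim compares these quantities with $\OPT$, and is proved in Appendix~\ref{app:scale}.

\begin{claim}\label{clm:scale}
\textup{(a)} $\beta^*\le2\,\OPT$.
\textup{(b)} Every $(x,p)\in\M_i$ has $\E[(p(v_i)-\beta\cdot x(v_i))_+]\le\pi_i$.
\textup{(c)} $\bar\pi\le C\cdot\OPT$.
\end{claim}

Next we set aside some bidders to whom goods can be resold. Since $\Lambda=L(W+1)$, for each good
$j$ we can greedily form disjoint sets of bidders $R_j^1,\dots,R_j^L$ with
\[
W\le\sum_{i\in R_j^q}\Pr[v_{ij}\ge\beta_j]<W+1\qquad\text{for all }q\in[L].
\]
Each bidder belongs to at most $k$ of the sets $R^q=\bigcup_jR_j^q$. Fix an optimal auction
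$(x^*,p^*)$. For some $q$, the bidders in $R^q$ pay at most $(k/L)\OPT=\delta\,\OPT$ in expectation
in this auction. We call such a $q$ {\em cheap}; the algorithm will try every $q$. With $q$ fixed,
we drop the superscript and put $W_j=\sum_{i\in R_j}\Pr[v_{ij}\ge\beta_j]\ge W$.

It remains to classify the types. Partition $[0,\beta^*]^k$ into at most $G^k$ boxes of side
$\beta^*/G$. Each box has $\ell_1$-diameter at most
\[
\phi=k\beta^*/G .
\]
A {\em cell} of bidder $i$ is the set of her non-high types in one box, if this set is nonempty.
For $i\notin R$, a cell is frequent if its probability is at least $\Gamma\pi_i/\bar\pi$
(read as $0$ if $\bar\pi=0$), and a type is frequent if it lies in a frequent cell.
For $i\in R$, every type is frequent. All other types are rare. A rare type is high or lies in a
cell that is not frequent, so
\begin{equation}\label{eq:rare}
\E\big[|A(v)|\big]\le k\Lambda+G^k\Gamma=\delta r/8 .
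\end{equation}

The following proposition is our main structural result. In it, $a_i$ is the part of her optimal
lottery that bidder $i$ keeps, $z_i$ is the part that she releases for resale, and $w_i$ is the
demand that the perturbation adds.

\begin{proposition}\label{prop:perturb}
Let $q$ be cheap. There are a mechanism $(x',p')$ and functions $a_i,w_i,z_i:T\to\R_+^k$ with
$x_i'=a_i+w_i$, such that the following hold at every profile $v$.
\begin{itemize}
\item[(i)] If $i\in R$ or $|A(v_{-i})|\ge r$, then bidder $i$ faces the zero rule and $z_i(v)=0$.
\item[(ii)] If $v_i$ is frequent, then $x_i'(v)$ is small.
\item[(iii)] We have $a_i(v)+z_i(v)\le x_i^*(v)$ for all $i$, $\ \sum_iw_i(v)\le3\delta s$, and
$\sum_iz_{ij}(v)\le B$ for all $j$.
\end{itemize}
Moreover, $\sum_i\E[p_i'(v)+\beta\cdot z_i(v)]\ge(1-6\delta)\OPT$.
\end{proposition}

We prove Proposition~\ref{prop:perturb} in Section~\ref{sec:perturb}, after deriving the theorem
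from it.

\begin{lemma}\label{lem:value}
If $q$ is cheap, the value of \eqref{lp} is at least $\frac{1-6\delta}{1+3\delta}\OPT$.
\end{lemma}

\begin{proof}
In this proof, an expectation conditioned on an event of probability zero is $0$.
For $i\notin R$, define
\[
(x_i^A(t),p_i^A(t))=\E\big[(x_i'(t,v_{-i}),\,p_i'(t,v_{-i}))\mid A(v_{-i})=A\big].
\]
This is an average of rules, hence a rule. It satisfies~\eqref{eq:small} by (ii), and it is zero
for $|A|>r$ by~(i).

The bidders in $R$ buy the released goods. Let $\zeta^A=\E[\sum_iz_i(v)\mid A(v)=A]$, which is zero
for $|A|>r$ by (i). For $i\in R$, note that $A(v_{-i})=A(v)$, and define
\[
x_i^A(t)=\sum_{j:\ i\in R_j,\ t_j\ge\beta_j}\frac{\zeta_j^A}{W_j}\,e_j,\qquad
p_i^A(t)=\beta\cdot x_i^A(t).
\]
By (iii), $\|x_i^A(t)\|_1\le kB/W=\eta$, so this lottery lies in $X_i$ and is small. Each type buys
exactly those offered quantities that she values at no less than their price, so this is a rule.
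The bidders in $R$ contribute exactly $\zeta^A$ to $\mu^A$, and exactly
$\sum_i\E[\beta\cdot z_i(v)]$ to the objective. The objective is therefore at least
$(1-6\delta)\OPT$.

Now consider~\eqref{eq:supply} for a pattern with $\Pr[A(v)=A]>0$. Given $A(v)=A$, the bidders
outside $A$ are independent, each conditioned on being frequent. Hence
\begin{equation}\label{eq:average}
\begin{aligned}
x_i^{A-i}(t)&=\E[x_i'(v)\mid A(v)=A]\qquad\text{for }(i,t)\in A,\\
\mu^A&=\E\Big[\sum_{i\notin A}x_i'(v)+\sum_iz_i(v)\ \Big|\ A(v)=A\Big].
\end{aligned}
\end{equation}
By (iii), $\sum_i(x_i'+z_i)\le\sum_ix_i^*+\sum_iw_i\le(1+3\delta)s$ at every profile. So the left
side of~\eqref{eq:supply} is at most $(1+3\delta)s$.

If $\Pr[A(v)=A]=0$, then some bidder $l\notin A$ has no frequent type. Her term
in~\eqref{eq:supply} is $0$ by definition, and every other term is conditioned on an event of
probability zero. The left side thus vanishes. Dividing all rules by $1+3\delta$ gives the required
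solution.
\end{proof}

\begin{algorithm}[ht]
\caption{Pattern Search}\label{alg:main}
\SetKwInOut{Input}{Input}\SetKwInOut{Output}{Output}
\Input{The type distributions, demands and supplies, and $\eps\in(0,1)$.}
\Output{An auction with revenue at least $(1-\eps)\OPT$.}
Set $\delta=1/\lceil12/\eps\rceil$, and compute $\beta$, the profits $\pi_i$ and the sets $R_j^q$\;
\For{$q=1,\dots,L$}{
  Classify the types as rare or frequent, using $R=R^q$\;
  Solve \eqref{lp}\;
}
\Return the auction of Lemma~\ref{lem:moment} for the solution of largest value\;
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Some $q$ is cheap. By Lemmas~\ref{lem:moment} and~\ref{lem:value}, Algorithm~\ref{alg:main} returns
an auction with revenue at least
\[
\frac{(1-\delta)(1-6\delta)}{(1+2\delta)(1+3\delta)}\OPT\ge(1-12\delta)\OPT\ge(1-\eps)\OPT .
\]
There are at most $(N+1)^{r+1}$ patterns of size at most $r+1$. Each contributes polynomially many
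variables and constraints, whose coefficients have polynomial bit length. The algorithm solves $L$
such programs, so it runs in time $N^{2^{O(k^2/\eps)}}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:perturb}}\label{sec:perturb}

By~\eqref{eq:rare}, profiles with many rare bidders are unlikely. Values may be arbitrarily large,
so we must also check that these profiles carry little revenue.

\begin{lemma}\label{lem:truncate}
Every auction $(x,p)$ satisfies
$\sum_i\E\big[p_i(v)\,\one\{|A(v_{-i})|\ge r\}\big]\le\delta\,\OPT$.
\end{lemma}

\begin{proof}
Fix a set $H$ of bidders and types for all bidders outside $H$. Running $(x,p)$ with these types,
and serving only $H$, is an auction by (F1). By independence, the bidders in $H$ therefore pay at
most $\OPT$ in expectation, conditionally on any types outside $H$. Let $E_H$ be the event that at
least $r/2$ bidders outside $H$ are rare. By~\eqref{eq:rare} and Markov's inequality,
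$\Pr[E_H]\le\delta/4$, and so
\[
\sum_i\E\big[p_i(v)\,\one\{i\in H\}\,\one\{E_H\}\big]\le\delta\,\OPT/4 .
\]
Now average over a uniformly random $H$. For any fixed $v$ and $i$ with $|A(v_{-i})|\ge r$, the
events $i\in H$ and $E_H$ both occur with probability at least $1/4$. The lemma follows, since
payments are nonnegative.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:perturb}]
Call a pair $(i,v_{-i})$ {\em closed} if $i\in R$ or $|A(v_{-i})|\ge r$, and {\em open} otherwise.
Let $(x,p)$ be obtained from $(x^*,p^*)$ by using the zero rule for every closed pair. It is an
auction by (F1). Since $q$ is cheap, Lemma~\ref{lem:truncate} shows that its revenue is at least
$(1-2\delta)\OPT$. Closed pairs will keep the zero rule, with $a_i=w_i=z_i=0$, which gives (i).

For each $\ell\in[L]$ we construct a mechanism and functions $a_i,w_i,z_i$, using the cutoff
$\eta_\ell=2^{-\ell}\eta$. The objects in the proposition are their averages over $\ell$.
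Fix $\ell$, and call a lottery {\em large} if its size exceeds $\eta_\ell$. By (F3), at most
$k/\eta_\ell\le B$ of the lotteries $x_i(v)$ are large at any profile.

\medskip\noindent{\em The perturbed rules.}
Fix an open pair $(i,v_{-i})$. Write $(x(t),p(t))$ for its rule and $u(t)=t\cdot x(t)-p(t)$.
The pair is {\em bad} if
\begin{itemize}
\item[(B1)] more than $h$ of the other bidders are high, or
\item[(B2)] bidder $i$ has a frequent cell in which every type $t$ has a large lottery $x(t)$.
\end{itemize}
Otherwise it is {\em good}. We always offer the {\em basic} options, which are $(0,0)$ and
$(1-\theta)(x(t),p(t))$ for every $t$ such that $x(t)$ is not large. For a good pair we also offer
the {\em premium} options
\[
\big((1-\theta)x(t)+\theta e_j,\ \ (1-\theta)p(t)+\theta\beta_j+\phi\big),
\qquad t\in T_i,\ j\in[k].
\]
These lotteries lie in $X_i$ by convexity. Let $(1-\theta)u_0(t)$ be the best utility of type $t$
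from a basic option. Then $u_0(t)\le u(t)$, with equality if $x(t)$ is not large. Put
$g(t)=\max_j(t_j-\beta_j)$. A best premium option for $t$ is built from her own option and a good
$j$ that attains $g(t)$. It is strictly better than every basic option exactly when
\begin{equation}\label{eq:premium}
(1-\theta)\big(u(t)-u_0(t)\big)+\theta g(t)>\phi .
\end{equation}
We assign favorite options as follows, and thereby obtain a rule.
\begin{itemize}
\item If the pair is good and~\eqref{eq:premium} holds, then $t$ takes this premium option.
We set $a_i=(1-\theta)x(t)$, $w_i=\theta e_j$ and $z_i=0$.
\item Otherwise, if $x(t)$ is not large, then $t$ takes $(1-\theta)(x(t),p(t))$.
We set $a_i=(1-\theta)x(t)$ and $w_i=z_i=0$.
\item Otherwise, $t$ takes a best basic option, and we say that she {\em switches}.
We let $w_i$ be her new lottery, and set $a_i=0$ and $z_i=x(t)$.
\end{itemize}

\noindent{\em Frequent types buy small lotteries.}
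Basic lotteries are small, and a bad pair has no others. Let $t$ be a frequent type in a good
pair. As (B2) fails, her cell contains a type $t'$ for which $x(t')$ is not large. Then
\[
u_0(t)\ge u(t')+(t-t')\cdot x(t')\qquad\text{and}\qquad u(t)\le u(t')+(t-t')\cdot x(t),
\]
where the second inequality is the incentive constraint of $t'$. Hence
$u(t)-u_0(t)\le\|t-t'\|_1\le\phi$. Also $g(t)\le0$, since $t$ is not high.
So~\eqref{eq:premium} fails and $t$ takes a basic option. Size is linear, so (ii) survives the
averaging over $\ell$.

\medskip\noindent{\em The added demand.}
Fix a profile $v$. In all cases $a_i+z_i\le x_i\le x_i^*$. At most $B$ bidders switch, so
$\sum_iz_{ij}\le B$.

By~\eqref{eq:premium}, a bidder who takes a premium option had a large lottery or is high.
If anyone takes a premium option, then (B1) fails for her, so at most $h+1$ bidders are high.
Premium options therefore add at most $\theta(B+h+1)=\delta\le\delta s_j$ to $\sum_iw_{ij}$.

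A bidder who switches adds at most $\eta_\ell s_j$, and she can switch only if
$\eta_\ell<\size(x_i(v))$. The cutoffs decrease geometrically, so the average over $\ell$ of the
total added in this way is at most
\[
\frac{s_j}{L}\sum_i\ \sum_{\ell:\ \eta_\ell<\size(x_i(v))}\eta_\ell
\ \le\ \frac{2s_j}{L}\sum_i\size(x_i(v))\ \le\ \frac{2ks_j}{L}=2\delta s_j .
\]
This proves (iii).

\medskip\noindent{\em Revenue.}
We prove the revenue bound for each $\ell$. A bidder who does not switch pays at least
$(1-\theta)p_i$. A bidder who switches has $p_i'+\beta\cdot z_i\ge\beta\cdot x_i$. Therefore
\begin{equation}\label{eq:loss}
\sum_i\E[p_i'+\beta\cdot z_i]\ \ge\ (1-\theta)(1-2\delta)\OPT
-\sum_i\E\big[(p_i-\beta\cdot x_i)_+\,\one\{i\text{ switches}\}\big].
\end{equation}
We bound the last sum in three parts.

If $t$ switches in a good pair, then~\eqref{eq:premium} fails, and so $g(t)\le\phi/\theta$.
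Individual rationality gives $p(t)-\beta\cdot x(t)\le(t-\beta)\cdot x(t)\le k\phi/\theta$.
At most $B$ bidders switch at any profile, so by Claim~\ref{clm:scale}(a) the good pairs
contribute at most
\[
\frac{Bk\phi}{\theta}=\frac{k^2B\beta^*}{G\theta}=\frac{\delta\beta^*}{2}\le\delta\,\OPT .
\]

Whether a pair is bad depends only on $v_{-i}$. By Claim~\ref{clm:scale}(b), bidder $i$ contributes
at most $\pi_i$ conditionally on any $v_{-i}$. If $\bar\pi=0$, the bad pairs contribute nothing, so
assume $\bar\pi>0$. By Markov's inequality, (B1) has probability at most $k\Lambda/h=\delta/C$.
These pairs contribute at most $\delta\bar\pi/C\le\delta\,\OPT$, by Claim~\ref{clm:scale}(c).

Finally, let $b_i$ be the probability that $(i,v_{-i})$ is open and satisfies (B2). Given such a
$v_{-i}$, the lottery $x_i(v)$ is large with probability at least $\Gamma\pi_i/\bar\pi$.
At most $B$ lotteries are large at any profile, so $\sum_ib_i\Gamma\pi_i/\bar\pi\le B$.
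These pairs contribute at most
\[
\sum_ib_i\pi_i\le\frac{B\bar\pi}{\Gamma}=\frac{\delta\bar\pi}{C}\le\delta\,\OPT .
\]
Since $\theta\le\delta$, the right side of~\eqref{eq:loss} is at least $(1-6\delta)\OPT$.
\end{proof}

\section{Anonymous Environments: Proof of Theorem~\ref{thm:anon}}

Here $X_i=\{x\in\R_+^k:\|x\|_1\le1\}$, and the environment is a downward-closed set
$F\subset\Z_+^k$ with $\|y\|_1\le m$ for all $y\in F$. After deleting services that can never be
provided, $F$ contains $e_1,\dots,e_k$. Lotteries are feasible if they are the marginals of a random
assignment whose vector of counts always lies in $F$. For a combinatorial auction with $m$ items,
the services are the $2^m-1$ nonempty bundles, and $F$ consists of the indicator vectors of
families of disjoint bundles.

Set $s=(m,\dots,m)$ and $\delta=1/(km\lceil12/\eps\rceil)$. Properties (F1)--(F3) hold, so
Claim~\ref{clm:scale}, Lemma~\ref{lem:truncate} and Proposition~\ref{prop:perturb} apply unchanged.
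Only the supply constraint of the program must be replaced.

We treat the frequent bidders as one {\em pool}, which may receive several services. For a pattern
$A$, let $P_A$ be the convex hull of the {\em outcomes}
\[
\big((c_i)_{i\in A},\,y\big)\quad\text{with}\quad c_i\in\{0,e_1,\dots,e_k\},\quad y\in\Z_+^k,\quad
\sum_{i\in A}c_i+y\in F .
\]
The origin and all standard basis vectors are outcomes. By convexity,
\begin{equation}\label{eq:absorb}
Q\in P_A,\quad Q'\ge0,\quad\|Q'\|_1\le\alpha\qquad\Longrightarrow\qquad Q+Q'\in(1+\alpha)P_A .
\end{equation}
We replace~\eqref{eq:supply} by the stronger constraint
\begin{equation}\label{eq:pool}
\big((x_i^{A-i}(t))_{(i,t)\in A},\ \mu^A\big)\in P_A\qquad\text{for all $A$ with }|A|\le r+1 .
\end{equation}
Each such $A$ has a bounded number of outcomes. With one variable for the weight of each outcome,
the program still has polynomial size.

\begin{proof}[Proof of Theorem~\ref{thm:anon}]
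We first bound the value of the program for a cheap $q$, using the rules from the proof of
Lemma~\ref{lem:value} before scaling. Fix $v$ with $A(v)=A$, and draw a feasible assignment with
marginals $x_i^*(v)$. When bidder $i$ receives service $j$, mark it as kept with probability
$a_{ij}/x_{ij}^*$, mark it as released with probability $z_{ij}/x_{ij}^*$, and discard it otherwise.
This is possible by Proposition~\ref{prop:perturb}(iii). Move to the pool all released services,
and all services kept by bidders outside $A$. The result is a random outcome, so its mean satisfies
\[
\Big((a_i)_{i\in A},\ \sum_{i\notin A}a_i+\sum_iz_i\Big)\in P_A .
\]
The vectors $w_i$ have total $\ell_1$-norm at most $3\delta km$. By~\eqref{eq:absorb}, replacing
each $a_i$ by $x_i'=a_i+w_i$ gives a point of $(1+3\delta km)P_A$. By~\eqref{eq:average}, the point
in~\eqref{eq:pool} is an average of such points; for a pattern of probability zero it is the
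origin. Dividing all rules by $1+3\delta km$ gives a solution of value at least
$\frac{1-6\delta}{1+3\delta km}\OPT$.

Next we turn any solution into an auction. We admit bidders as in Lemma~\ref{lem:moment}, and divide
their rules by $\lambda=1+2\delta km$. As before, this is a mechanism, and it earns at least
$(1-\delta)/\lambda$ times the value of the solution. To see that it is feasible, fix $v$ and let
$A=A(v)$; we may assume $|A|\le r+1$. Let $\xi_i=x_i^{A(v_{-i})}(v_i)$ be the unscaled lottery of
bidder $i$, let $I$ be the set of admitted frequent bidders, and put $\nu=\mu^A+2\delta s$.
By~\eqref{eq:frequent}, $\sum_{i\in I}\xi_i\le\nu$.

By~\eqref{eq:pool} and~\eqref{eq:absorb}, we can draw an outcome $((c_i)_{i\in A},y)$ with mean
$((\xi_i)_{i\in A},\nu)/\lambda$. Each admitted rare bidder receives $c_i$. To distribute the pool,
consider the matrix $M_{ij}=y_j\xi_{ij}/\nu_j$ for $i\in I$ and $j\in[k]$. Column $j$ sums to at
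most $y_j$. Since $y_j\le m$, $\nu_j\ge2\delta m$ and $\xi_i$ is small, row $i$ sums to at most
\[
\frac{\|\xi_i\|_1}{2\delta}\le\frac{m\eta}{2\delta}\le1 .
\]
By the integrality of flows, $M$ is the matrix of marginals of a random assignment that gives each
bidder at most one service and uses service $j$ at most $y_j$ times. The overall counts lie in $F$,
because $F$ is downward closed. Bidder $i\in I$ receives service $j$ with probability
$\E[y_j]\xi_{ij}/\nu_j=\xi_{ij}/\lambda$, as her rule requires.

All these steps take polynomial time. Trying every $q$ gives revenue at least
\[
\frac{(1-\delta)(1-6\delta)}{(1+2\delta km)(1+3\delta km)}\OPT
\ge(1-12\delta km)\OPT\ge(1-\eps)\OPT .\qedhere
\]
\end{proof}

\begin{thebibliography}{CDW12b}

\bibitem[AFH$^+$12]{AFH12}
S.~Alaei, H.~Fu, N.~Haghpanah, J.~Hartline, and A.~Malekian.
Bayesian optimal auctions via multi- to single-agent reduction. In {\em EC}, 2012.

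\bibitem[Ala11]{Ala11}
S.~Alaei. Bayesian combinatorial auctions: Expanding single buyer mechanisms to many buyers.
In {\em FOCS}, 2011.

\bibitem[CDS17]{CDS17}
Y.~Cheng, I.~Diakonikolas, and A.~Stewart. Playing anonymous games using simple strategies.
In {\em SODA}, 2017.

\bibitem[CDW12a]{CDW12a}
Y.~Cai, C.~Daskalakis, and S.~M. Weinberg.
An algorithmic characterization of multi-dimensional mechanisms. In {\em STOC}, 2012.

\bibitem[CDW12b]{CDW12b}
Y.~Cai, C.~Daskalakis, and S.~M. Weinberg.
Optimal multi-dimensional mechanism design: Reducing revenue to welfare maximization.
In {\em FOCS}, 2012.

\bibitem[CH13]{CH13}
Y.~Cai and Z.~Huang. Simple and nearly optimal multi-item auctions. In {\em SODA}, 2013.

\bibitem[CS02]{CS02}
V.~Conitzer and T.~Sandholm. Complexity of mechanism design. In {\em UAI}, 2002.

\bibitem[DFK11]{DFK11}
S.~Dobzinski, H.~Fu, and R.~Kleinberg. Optimal auctions with correlated bidders are easy.
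In {\em STOC}, 2011.

\bibitem[DFN$^+$19]{DFN19}
P.~D\"utting, Z.~Feng, H.~Narasimhan, D.~C. Parkes, and S.~S. Ravindranath.
Optimal auctions through deep learning. In {\em ICML}, 2019.

\bibitem[DP15]{DP15}
C.~Daskalakis and C.~H. Papadimitriou. Approximate Nash equilibria in anonymous games.
{\em Journal of Economic Theory}, 156:207--245, 2015.

\bibitem[DW12]{DW12}
C.~Daskalakis and S.~M. Weinberg. Symmetries and optimal multi-dimensional mechanism design.
In {\em EC}, 2012.

\bibitem[GHW01]{GHW01}
A.~V. Goldberg, J.~D. Hartline, and A.~Wright. Competitive auctions and digital goods.
In {\em SODA}, 2001.

\bibitem[KMS$^+$19]{KMS19}
P.~K. Kothari, D.~Mohan, A.~Schvartzman, S.~Singla, and S.~M. Weinberg.
Approximation schemes for a unit-demand buyer with independent items via symmetries.
In {\em FOCS}, 2019.

\bibitem[LLW26]{LLW26}
B.~Liu, Z.~Liu, and Z.~Wang. Optimal multi-item auctions with i.i.d.\ values.
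arXiv:2610.11051, 2026.

\bibitem[LSX26]{LSX26}
T.~Lin, Y.~Shi, and H.~Xie. Computing near-optimal auctions with linear-size menus.
arXiv:2612.30903, 2026.

\bibitem[Ma26]{Ma26}
Y.~Ma. Advancing revenue certificates for auction design. arXiv:2612.46416, 2026.

\bibitem[Mye81]{Mye81}
R.~B. Myerson. Optimal auction design.
{\em Mathematics of Operations Research}, 6(1):58--73, 1981.

\bibitem[NST12]{NST12}
K.~Nissim, R.~Smorodinsky, and M.~Tennenholtz.
Approximately optimal mechanism design via differential privacy. In {\em ITCS}, 2012.

\bibitem[OM26]{OM26}
G.~Okada and S.~Mikami.
Revenue-optimal auctions for two additive bidders with two uniformly valued items.
arXiv:2611.38727, 2026.

\bibitem[Yao15]{Yao15}
A.~C.-C. Yao. An $n$-to-1 bidder reduction for multi-item auctions and its applications.
In {\em SODA}, 2015.

\bibitem[Yao17]{Yao17}
A.~C.-C. Yao. Dominant-strategy versus Bayesian multi-item auctions: Maximum revenue determination
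and comparison. In {\em EC}, 2017.

\end{thebibliography}

\appendix
\section*{Appendix}

\section{Proof of Claim~\ref{clm:scale}}\label{app:scale}

\begin{itemize}
\item[(a)]
Choose $j$ with $\beta_j=\beta^*$. Sell one unit of good $j$ at price $\beta_j$ to the first bidder
with $v_{ij}\ge\beta_j$. This is an auction by (F2). The probability of no sale is
$\prod_i(1-\Pr[v_{ij}\ge\beta_j])\le\exp(-\Lambda)\le1/2$, so $\OPT\ge\beta^*/2$.

\item[(b)]
Call an option $(x,p)$ {\em profitable} if $p>\beta\cdot x$. Given a rule, offer only its profitable
options and $(0,0)$. Types whose option was profitable keep it, and the others choose a favorite
from the new list. Under this {\em pruned} rule, the profit from each type $t$ is at least
$(p(t)-\beta\cdot x(t))_+$. Its expected profit is at most $\pi_i$ by definition.

\item[(c)]
For each bidder, prune a rule that attains $\pi_i$. The pruned rule has expected payment at least
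$\pi_i$. A type $t$ that is not high has $t\cdot x\le\beta\cdot x<p$ for every profitable option, so
she buys nothing.

Invite each bidder independently with probability $1/(2k\Lambda)$. An invited bidder faces her
pruned rule if no other invited bidder is high, and everyone else faces the zero rule. At most one
bidder buys anything. So this is an auction for every set of invitations by (F2), and for their
average by (F1). The expected number of invited high bidders is at most $1/2$. Hence bidder $i$
faces her pruned rule with probability at least $1/(4k\Lambda)=1/C$, independently of $v_i$.
It follows that $\OPT\ge\bar\pi/C$. \qed
\end{itemize}

\end{document}
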